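\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{cite}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[A local gap implies the split property]{A local gap implies the split property for frustration-free spin systems in every dimension}
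\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nondegenerate ground state of a locally gapped, frustration-free quantum spin system on $\zz^d$ is exponentially close in norm to a product state on any two distant regions. It follows that the state has the split property for cones, in every dimension, and so does every state in its gapped phase. We assume neither commutativity, translation invariance nor local topological order. For ground spaces of arbitrary degeneracy, we prove that the maximally mixed ground state is an approximate quantum Markov network.
\end{abstract}

\maketitle

\section{Introduction}

The unique gapped ground state of a finite-range quantum spin chain is quasi-equivalent to the product of its restrictions to the two half-chains. Matsui \cite{Ma} deduced this \textit{split property} from the area law of Hastings \cite{H}, and Ogata's index for symmetry protected phases is built on it \cite{O}. Moon \cite{Mo} showed that it survives quasi-local automorphisms with power-law tails, so that it holds throughout any gapped phase which contains one split state.

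\medskip

On $\zz^d$ with $d\geq 2$, the corresponding property concerns two separated cones. It has been verified for the toric code and the abelian quantum double models \cite{N,FN}, and it is a hypothesis in the sector theory of anyons \cite{N2,CNN}. Its stability, which \cite{Mo} leaves aside, was proven for $d=2$ by Naaijkens and Ogata \cite{NO}. Fast decay of mutual information is also known to be stable \cite{Y}. These theorems carry the property from one state to another. They do not say when a spectral gap produces it.

\medskip

The difficulty is that exponential clustering \cite{HK,NS} controls only products $O_XO_Y$ of observables from two regions $X$ and $Y$, whereas the split property concerns all observables of $X\cup Y$. Passing from the former to the latter costs a power of the effective Schmidt rank, and quantum expanders show that weak correlations can hide a large amount of entanglement (see \cite{AHL}). On a chain the area law keeps this rank bounded. For $d\geq 2$ it is exponential in the boundary even if an area law holds. Area laws themselves are known for $d=2$, up to a subpolynomial factor for locally gapped frustration-free systems \cite{AAG} and, by a recent preprint, under a global gap alone \cite{OAI}. In general dimension they are known under additional hypotheses, such as local topological order \cite{MZ}.

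\medskip

Our main result is that a nondegenerate ground state $\omega$ of a locally gapped, frustration-free interaction satisfies
\begin{equation}\label{eq:intro}
\norm{\omega_{X\cup Y}-\omega_X\otimes\omega_Y}\leq 2C\sum_{x\in X}e^{-\dist(x,Y)/\xi}
\end{equation}
in every dimension and for all disjoint $X,Y$, finite or infinite. Whenever the sum is finite, $\omega$ is split (Theorem \ref{thm:split}). This comes from a factorization of the ground state projection which holds for any degeneracy (Theorem \ref{thm:main}). The factorization also extends the Markov property of commuting Hamiltonians \cite{BP} to noncommuting ground spaces, with exponentially small error (Theorem \ref{thm:markov}). In Section \ref{sec:phases} we pass to power-law interactions and to whole gapped phases, which may contain frustrated models. We are not aware of an earlier derivation of \eqref{eq:intro}, or of the split property for cones, from a spectral hypothesis on noncommuting interactions in general dimension. We do not prove these statements under a global gap alone.

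\medskip

The proof writes the ground state projection as a long product of local projections, and expands this product in the world lines of excitations. Each term of the expansion is cut along a surface which few world lines cross. Its two halves can then be moved past $O_X$ and $O_Y$, and the resulting bound does not involve the dimension of either region. We borrow the detectability lemma from \cite{AALV,AAV} and the device of choosing the best of several cuts from \cite{ALV,AKLV}. The expansion is modelled on backward explorations of classical spin dynamics \cite{LS,AJ}.

\subsection{Notations and assumptions}

Let $\Gamma$ be any subset of $\zz^d$, with the maximum metric $|x-y|$ and balls $B(x,s)=\set{y\in\Gamma:|x-y|\leq s}$. The onsite algebra is $M_n(\cc)$ with $n\geq 2$. For $X\subset\Gamma$, let $\A_X$ be the quasi-local algebra of $X$, and let $\omega_X$ be the restriction of a state $\omega$ to $\A_X$. When a representation of $\A_\Gamma$ on a Hilbert space $\HH$ is given, we omit its symbol and write
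\begin{equation}
\M_X=\A_X'',\qquad \N_X=\A_{\Gamma\setminus X}'\supset\M_X .
\end{equation}

Until Section \ref{sec:phases}, an interaction $\Phi$ assigns to each finite nonempty $Z\subset\Gamma$ an operator $\Phi(Z)\in\A_Z$ such that, for some integer $R\geq1$,
\begin{equation}\label{eq:interaction}
\Phi(Z)\geq0,\qquad \Phi(Z)=0\ \text{ if }\diam Z>R,\qquad \sup_{x}\sum_{Z\ni x}\norm{\Phi(Z)}\leq1 .
\end{equation}
For finite $\La$, let $H_\La=\sum_{Z\subset\La}\Phi(Z)$. Let $P_\La\in\A_\La$ be the projection onto its kernel, and put $Q_\La=1-P_\La$. In a given representation, $P$ denotes the projection onto $\bigcap_Z\ker\Phi(Z)$.

\medskip

By a \textit{ground state} of $\Phi$ we mean a state with $\omega(\Phi(Z))=0$ for all $Z$, and $\Phi$ is \textit{frustration-free} if it has one. A ground state is \textit{nondegenerate} if $P$ has rank one in its GNS representation. It is then pure, because $P\in\M_\Gamma$ projects onto a cyclic vector. If $\Phi$ has only one ground state, that state is nondegenerate, but the definition also allows other ground states in other representations.

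\begin{definition}\label{def:gap}
$\Phi$ has a \textbf{local gap} if there are $\gamma\in(0,1]$ and a function $\ell:\nn\to\nn$, with $s^{-1}\log\ell(s)\to0$, such that
\begin{equation}\label{eq:gap}
H_{B(x,\ell(s))}\geq\gamma\,Q_{B(x,s)}\qquad\text{for all }x\in\Gamma,\ s\in\nn .
\end{equation}
\end{definition}

The case $\ell(s)=s$ is the usual requirement that the Hamiltonians of cubes be uniformly gapped. Noncommuting examples can be found in \cite{JL}. Definition \ref{def:gap} is weaker, since it permits gapless modes at the boundary of a cube.

\begin{definition}\label{def:split}
Let $X,Y\subset\Gamma$ be disjoint. A state $\omega$ is \textbf{split for $(X,Y)$} if $\omega_{X\cup Y}$ is quasi-equivalent to $\omega_X\otimes\omega_Y$. It has the \textbf{split property for cones} if this holds whenever there is $c>0$ such that $|x-y|\geq c(|x|+|y|)$ for all $x\in X$ and $y\in Y$ outside a finite set.
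\end{definition}

The last condition holds for two cones whose closed sets of directions are disjoint. For $d=1$ it holds for the two half-chains.

\section{Factorization of the ground state projection}

Throughout this section $\Phi$ has a local gap, and the representation is arbitrary.

\subsection{Local estimates}

Call $Z$ a \textit{term} if $\Phi(Z)\neq0$. Choose a base point $x_Z\in Z$ for each term. Let $q_Z\geq\Phi(Z)$ be the support projection of $\Phi(Z)$, and call $1-q_Z$ its \textit{gate}. There is $g=g(d,R)$ such that every term meets fewer than $g$ other terms. So we can color the terms with $g$ colors in such a way that terms of one color are disjoint.

\medskip

Let $r\in\nn$ be a parameter, to be fixed in the proof of Proposition \ref{prop:expansion}, and set
\begin{equation}
N=gr,\quad s=R(N+1),\quad L=\max\set{\ell(s),s},\quad \theta=(1+\gamma/g^2)^{-1/2},\quad Q_x=Q_{B(x,R)} .
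\end{equation}
Note that $q_Z\leq Q_x$ for $x\in Z$.

\begin{lemma}\label{lem:local}
Let $x\in\Gamma$ and $u\in\nn$.
\begin{enumerate}
\item[(a)] If $D$ is a finite product of gates of one color, then $Q_{B(x,u)}D=Q_{B(x,u)}DQ_{B(x,u+R)}$.
\item[(b)] Let $D$ be a product of the gates of finitely many distinct terms, among them all terms contained in $B(x,L)$. If $u\leq s$, then $\norm{Q_{B(x,u)}D}\leq\theta$.
\item[(c)] If $M\in\A_{B(x,2L)}$ and $M=MQ_{B(x,s)}$, then $M=\sum_{y\in B(x,L)}M_y$, where
\[
M_y=M_yQ_y\in\A_{B(x,2L)},\qquad\norm{M_y}\leq\gamma^{-1}\norm{M}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The gates of $D$ commute. Those contained in $B(x,u+R)$ act trivially on the range of $P_{B(x,u+R)}$. The others are disjoint from $B(x,u)$, so they commute with $Q_{B(x,u)}$. Hence $Q_{B(x,u)}DP_{B(x,u+R)}=0$.

\medskip

(b) We use the argument of \cite{AAV}. Write $D=(1-q_p)\cdots(1-q_1)$. For a vector $\phi=\phi_0$, let $\phi_j=(1-q_j)\phi_{j-1}$. Then $q_i\phi_i=0$ and $\norm{q_i\phi_j}\leq\norm{q_i\phi_{j-1}}+\norm{q_j\phi_{j-1}}$, and the last summand can be omitted if the $i$th and $j$th terms are disjoint. Iterating in $j$ and applying the Cauchy--Schwarz inequality gives
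\begin{equation}
\sum_i\norm{q_iD\phi}^2\leq g^2\sum_j\norm{q_j\phi_{j-1}}^2=g^2\big(\norm{\phi}^2-\norm{D\phi}^2\big).
\end{equation}
By \eqref{eq:gap}, the left side is at least $\gamma\norm{Q_{B(x,u)}D\phi}^2$. Since $\norm{D\phi}\geq\norm{Q_{B(x,u)}D\phi}$, the claim follows.

\medskip

(c) Let $G=\sum_{y\in B(x,L)}Q_y$. Grouping terms by their base points gives $G\geq H_{B(x,L)}\geq\gamma Q_{B(x,s)}$. Thus $M^*M\leq\gamma^{-1}\norm{M}^2G$, and in particular $M$ vanishes on $\ker G$. Put $M_y=MG^{-1}Q_y$, with the inverse taken on the support of $G$. These operators sum to $M$. The bound follows from $\norm{MG^{-1/2}}\leq\gamma^{-1/2}\norm{M}$ and $\norm{G^{-1/2}Q_y}\leq1$.
\end{proof}

\subsection{Expansion in world lines}

For each color, the product of all gates of that color converges strongly to a projection, which we call a \textit{layer}. Let $\K$ be the $r$th power of the product of the $g$ layers. Thus $\K$ is a product of $N$ layers. The gates in the $j$th layer from the left are said to have \textit{depth} $j$, and from now on we distinguish occurrences of a gate at different depths.

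\medskip

A vector is fixed by a product of projections only if it is fixed by each factor. So the mean ergodic theorem gives
\begin{equation}\label{eq:ergodic}
\frac1{T_0}\sum_{T=1}^{T_0}\K^T\longrightarrow P\quad\text{strongly, as }T_0\to\infty .
\end{equation}
For finite $V\subset\Gamma$, let $\K_V$ be obtained from $\K$ by deleting all gates which meet $V$.

\begin{proposition}\label{prop:expansion}
There are a choice of $r$ and constants $K,\lambda\geq1$, depending only on $d,R,\gamma$ and $\ell$, with the following property. For every finite nonempty $V\subset\Gamma$ and every $T\in\nn$ there is a finite expansion
\begin{equation}\label{eq:expansion}
\K^T=\K_V^T+\sum_hW_h ,
\end{equation}
in which each $h$ carries a finite nonempty set $S(h)\subset\Gamma$ and numbers $\nu(h),w(h)\geq0$ such that:
\begin{enumerate}
\item[(i)] $W_h=W_hQ_y$ for every $y\in S(h)$.
\item[(ii)] $W_h$ is a product of projections commuting with $\A_V$ and of at most $\lambda\nu(h)$ local factors. Each local factor is supported in a set of diameter at most $4L$, and the product of their norms is at most $w(h)$.
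\item[(iii)] For every finite nonempty $S\subset\Gamma$,
\begin{equation}\label{eq:weights}
\sum_{h:\,S(h)=S}2^{\nu(h)}w(h)\leq\prod_{y\in S}Ke^{\,2-\dist(y,V)/L}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Call a finite set $S$ \textit{separated} if its points have mutual distances greater than $4L$, and write $\widehat Q_S=\prod_{x\in S}Q_x$. We first expand $\widehat Q_S\K$ for a separated, possibly empty, set $S$.

\medskip

\noindent\textit{Step 1: marks.} We maintain a set of \textit{marks}, each of which is a site together with a depth and a factor. Initially the marks are the points $x\in S$, with depth $0$ and factor $Q_x$. Go through the finitely many gates of $\K$ which meet $V$, in order of increasing depth. If the base point $x_Z$ of the current gate is within distance $4L$ of an existing mark, keep the gate. Otherwise split $1-q_Z$ into its two summands. In the first the gate is deleted. In the second it is replaced by $-q_Z$, and $x_Z$ becomes a new mark, with the depth of the gate and the factor $-q_Z$. We call such a mark a \textit{birth}.

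This writes $\widehat Q_S\K$ as a finite sum, indexed by the set of births. In each summand the marks form a separated set, and every birth is within distance $R\leq L$ of $V$.

\medskip

\noindent\textit{Step 2: the operator of a mark.} Fix a summand. For a mark $x$ of depth $i$, define its \textit{cone} to consist of the gates $1-q_Z$ of depth $j>i$ with $Z\subset B(x,L+jR)$. The cone lies in $B(x,2L)$. All its gates are present in the summand, because those which meet $V$ were treated after $x$ had been marked. Let $M_x$ be the factor of $x$, multiplied on the right by the ordered product of its cone.

Suppose a gate stands in a layer to the right of a factor of $M_x$ and overlaps that factor. Then it belongs to the cone of $x$, since terms have diameter at most $R$. Moreover, factors in the same layer commute, and the balls $B(x,2L)$ of different marks are disjoint. So the summand equals $U\prod_xM_x$, where $U$ is the ordered product of all remaining gates.

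By Lemma \ref{lem:local}(a), applied once for each layer, $M_x=M_xQ_{B(x,s)}$. For a birth we use only $\norm{M_x}\leq1$. For $x\in S$ we have $M_x=Q_xD_1\cdots D_r$, where each $D_j$ consists of $g$ layers of the cone and so contains every term in $B(x,L)$. Parts (a) and (b) of the lemma give
\begin{equation}\label{eq:small}
\norm{M_x}\leq\prod_{j=1}^r\norm{Q_{B(x,R+(j-1)gR)}D_j}\leq\theta^r\qquad(x\in S).
\end{equation}

\medskip

\noindent\textit{Step 3: passing the marks on.} Decompose $M_x=\sum_{y}M_{x,y}$ by Lemma \ref{lem:local}(c). The summand becomes a sum of operators
\begin{equation}\label{eq:step}
W=U\prod_xM_{x,f(x)},
\end{equation}
where $f$ assigns to each mark $x$ a site $f(x)\in B(x,L)$. The projection $Q_{f(x)}$ is supported in $B(x,2L)$, so $W=WQ_{f(x)}$ for every mark $x$. By some fixed rule, choose a maximal separated subset $S'$ of the image of $f$. Then $W=W\widehat Q_{S'}$.

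By maximality, every mark is within distance $5L$ of a point of $S'$. A ball of radius $5L$ contains at most $k=3^d$ separated points, so there are at most $k|S'|$ marks. This has three consequences.

First, take as the local factors of $W$ the $M_{x,f(x)}$ and the gates of $U$ which meet $V$. Each such gate has its base point within $4L$ of a mark, and in each layer a site is the base point of at most one term. So there are at most $\lambda|S'|$ local factors, where $\lambda=k(1+N(8L+1)^d)$. The other gates of $U$ form projections which commute with $\A_V$.

Second, by \eqref{eq:small}, the product of the norms of the local factors is at most $\gamma^{-k|S'|}\theta^{r|S|}$.

Third, the set $S$, the births and the map $f$ are determined by the triples $(x,\text{depth of }x,f(x))$. We call this set of triples the \textit{data} of the step. For a given $S'$ there are at most $J^{|S'|}$ possible data, where
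\begin{equation}
J=\big(1+(N+1)(10L+1)^{2d}\big)^k .
\end{equation}

\medskip

\noindent\textit{Step 4: iteration.} Number the factors of $\K^T$ from right to left, and put $S_T=\emptyset$. For $t=T,\dots,1$, apply Steps 1--3 to $\widehat Q_{S_t}\K$, and let $S_{t-1}$ be the resulting set $S'$. This expands $\K^T$ into products $W_h$ of $T$ operators of the form \eqref{eq:step}, indexed by the sequences $h$ of data. The sequence without births contributes $\K_V^T$. For every other sequence $S_0\neq\emptyset$, and we set
\begin{equation}
S(h)=S_0,\qquad\nu(h)=\sum_{t=0}^{T-1}|S_t|,\qquad w(h)=\prod_{t=1}^T\gamma^{-k|S_{t-1}|}\theta^{r|S_t|}.
\end{equation}
Properties (i) and (ii) follow from Step 3.

\medskip

\noindent\textit{Step 5: summation.} Let $K=2J\gamma^{-k}$. Since $N\leq L$ and $\log L=o(r)$, we have $\log K=o(r)$. Fix $r$ so large that $K\theta^r\leq e^{-1}$. Since $S_T=\emptyset$,
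\begin{equation}\label{eq:rewrite}
2^{\nu(h)}w(h)=K^{|S_0|}\,(K\theta^r)^{\sum_{t\geq1}|S_t|}\,\prod_{t=1}^TJ^{-|S_{t-1}|}.
\end{equation}
For fixed $S_0$, the last product sums over $h$ to at most $1$. Indeed, the data of step $t$ determine $S_t$, and given $S_{t-1}$ they take at most $J^{|S_{t-1}|}$ values.

Each $y\in S_0$ is the image of a mark of step $1$. That mark is either a birth or a point of $S_1$, and in the second case it is the image of a mark of step $2$. Continuing in this way, we obtain a world line from $y$ which ends at a birth. Its steps have length at most $L$. So if it passes through points of $S_1,\dots,S_j$ before the birth, then $\dist(y,V)\leq(j+2)L$. World lines of different points $y$ are disjoint, because a mark has only one image. Hence
\begin{equation}
\sum_{t\geq1}|S_t|\geq\sum_{y\in S_0}\big(\dist(y,V)/L-2\big).
\end{equation}
Inserting this in \eqref{eq:rewrite} proves (iii).
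\end{proof}

\subsection{A completely bounded estimate}

Let $X,Y\subset\Gamma$ be disjoint, with $Y$ finite. As $\A_Y$ is a full matrix algebra commuting with $\N_X$, the two generate a copy of $\N_X\otimes\A_Y$. Define a linear map on it by
\begin{equation}
\Delta_{X,Y}(O_XO_Y)=PO_YPO_XP-PO_YO_XP,\qquad O_X\in\N_X,\ O_Y\in\A_Y .
\end{equation}

\begin{theorem}\label{thm:main}
Suppose $\Phi$ has a local gap. There are constants $\xi=\xi(d,R,\gamma,\ell)$ and $C=C(d,R,\gamma,\ell,n)$ such that, with
\begin{equation}\label{eq:eps}
\ep(X,Y)=C\sum_{x\in X}e^{-\dist(x,Y)/\xi},
\end{equation}
the following holds in every representation. If $X,Y$ are disjoint, $Y$ is finite and $\ep(X,Y)\leq1$, then the completely bounded norm of $\Delta_{X,Y}$ satisfies
\begin{equation}
\norm{\Delta_{X,Y}}_{\mathrm{cb}}\leq\ep(X,Y).
\end{equation}
\end{theorem}

\begin{proof}
With the constants of Proposition \ref{prop:expansion}, put
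\begin{equation}
\kappa=n^{2(4L+1)^d},\qquad m=\lceil\lambda\log_2\kappa\rceil,\qquad\xi=L,\qquad C=2K(2R+1)^de^{4m+3}.
\end{equation}
We may assume that $X$ and $Y$ are nonempty. Then $\ep(X,Y)\leq1$ forces $\dist(X,Y)>4Lm$. So the sets
\[
Y_i=\set{z\in\Gamma:\dist(z,Y)\leq4Li},\qquad 1\leq i\leq m,
\]
are disjoint from $X$. Apply the proposition with $V=Y_m$. Since $\K_V$ commutes with $O_Y$ and $P\K_V=P$,
\begin{equation}\label{eq:DeltaT}
\Delta_T(O_XO_Y):=PO_Y\K^TO_XP-PO_YO_XP=\sum_hPO_YW_hO_XP .
\end{equation}
If $\dist(y,X)>R$, then $Q_yO_XP=O_XQ_yP=0$. By (i), we may therefore restrict the sum to those $h$ for which $S(h)$ lies in $X'=\set{y\in\Gamma:\dist(y,X)\leq R}$.

\medskip

Fix such an $h$. A set of diameter at most $4L$ meets both $Y_i$ and its complement for at most one $i$. By (ii), there is an $i$ for which at most $\lambda\nu(h)/m$ local factors of $W_h$ do so. Expand each of these factors in matrix units on the part of its support inside $Y_i$. It becomes a sum of at most $\kappa$ products of an operator inside $Y_i$ and an operator outside $Y_i$, and no product has larger norm than the factor itself. Every other factor of $W_h$ lies in $\A_{Y_i}$ or in $\A_{Y_i}'$. Since $\kappa^{\lambda/m}\leq2$, we obtain a sum of at most $2^{\nu(h)}$ terms,
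\begin{equation}
W_h=\sum_\alpha A_\alpha B_\alpha,\qquad A_\alpha\in\A_{Y_i},\quad B_\alpha\in\A_{Y_i}',\quad\norm{A_\alpha}\norm{B_\alpha}\leq w(h).
\end{equation}
Now $B_\alpha$ commutes with $A_\alpha$ and $O_Y$, and $A_\alpha$ commutes with $O_X$. Hence
\begin{equation}\label{eq:exchange}
PO_Y\,A_\alpha B_\alpha\,O_XP=PB_\alpha\,(O_XO_Y)\,A_\alpha P .
\end{equation}
The map $O\mapsto PB_\alpha OA_\alpha P$ has completely bounded norm at most $w(h)$. Summing over $\alpha$ and $h$ with \eqref{eq:weights} gives
\begin{equation}
\norm{\Delta_T}_{\mathrm{cb}}\leq\prod_{y\in X'}\big(1+Ke^{\,2-\dist(y,V)/L}\big)-1\leq e^{\ep(X,Y)/2}-1\leq\ep(X,Y).
\end{equation}
In the second inequality we used that $\dist(y,V)\geq\dist(x,Y)-(4m+1)L$ when $|x-y|\leq R$. By \eqref{eq:ergodic}, the averages of $\Delta_T$ over $T$ converge to $\Delta_{X,Y}$ pointwise in the strong topology, so the bound passes to the limit.
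\end{proof}

\section{Split states}

\subsection{Decay of correlations in norm and the split property}

We first record a criterion which follows from standard facts about factors (compare \cite{DL}).

\begin{lemma}\label{lem:criterion}
Let $\omega$ be a pure state with GNS space $\HH$ and cyclic vector $\Omega$, and let $X,Y$ be disjoint. Let the symbol $\B$ stand either for $\M$ throughout or for $\N$ throughout. Suppose that, for some finite $\Sigma$, the vector state of $\Omega$ on $\B_{X\setminus\Sigma}\otimes_{\min}\A_{Y\setminus\Sigma}$ has distance less than $2$ from the product of its marginals. Then $\omega$ is split for $(X,Y)$, and there is a Type I factor $\mathfrak F$ with $\M_Y\subset\mathfrak F\subset\B_X'$.
\end{lemma}

\begin{proof}
For every finite $\La$, the algebra $\B_X\vee\M_Y$ is the tensor product of the matrix algebra $\A_{(X\cup Y)\cap\La}$ and $\B_{X\setminus\La}\vee\M_{Y\setminus\La}$. Its center lies in the second tensor factor, and so commutes with $\A_\La$. By irreducibility the center is trivial. The same argument applies to any subsets of $X$ and $Y$, including empty ones.

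Thus the representations of $\B_{X\setminus\Sigma}\otimes_{\min}\A_{Y\setminus\Sigma}$ on $\HH$ and on $\HH\otimes\HH$ are both factorial. Normal states of disjoint representations have distance $2$, so these two representations are quasi-equivalent. Tensoring with $\A_{(X\cup Y)\cap\Sigma}$, we see that multiplication extends to an isomorphism $\M_Y\,\bar\otimes\,\B_X\to\M_Y\vee\B_X$. Restricting it to $\M_Y\,\bar\otimes\,\M_X$ shows that $\omega$ is split for $(X,Y)$.

If $\M_Y$ or $\B_X$ is of Type I, take $\mathfrak F=\M_Y$ or $\mathfrak F=\B_X'$, respectively. Otherwise, the representation of $\M_Y\,\bar\otimes\,\B_X$ on $\HH$ is equivalent to a subrepresentation of the one on $(\HH\otimes\ell^2)\otimes\HH$. It is given by a projection $e$ in the factor $(\M_Y'\,\bar\otimes\,B(\ell^2))\,\bar\otimes\,\B_X'$. This projection is equivalent to a product $e_1\otimes e_2$. In Type III take $e_1=e_2=1$. In Type II take $e_2$ finite and nonzero, and choose $e_1$ in the Type $\mathrm{II}_\infty$ factor $\M_Y'\,\bar\otimes\,B(\ell^2)$ so that the traces agree. Then $\HH\cong e_1(\HH\otimes\ell^2)\otimes e_2\HH$, with $\M_Y$ acting on the first tensor factor and $\B_X$ on the second. Let $\mathfrak F$ consist of all bounded operators on the first.
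\end{proof}

\begin{theorem}\label{thm:split}
Suppose $\Phi$ has a local gap and $\omega$ is a nondegenerate ground state. For all disjoint $X,Y\subset\Gamma$,
\begin{equation}\label{eq:decay}
\norm{\omega_{X\cup Y}-\omega_X\otimes\omega_Y}\leq2\ep(X,Y).
\end{equation}
If $\ep(X,Y)<\infty$, then $\omega$ is split for $(X,Y)$, and in its GNS representation there is a Type I factor $\mathfrak F$ with
\begin{equation}\label{eq:inclusion}
\M_Y\subset\mathfrak F\subset\M_{\Gamma\setminus X}.
\end{equation}
In particular, $\omega$ has the split property for cones.
\end{theorem}

\begin{proof}
The bound is trivial if $\ep(X,Y)>1$, so suppose $\ep(X,Y)\leq1$. For finite $Y'\subset Y$ we have $\ep(X,Y')\leq\ep(X,Y)$. Since $P$ projects onto $\Omega$,
\[
\Delta_{X,Y'}(O_XO_{Y'})=\big(\ip{\Omega,O_X\Omega}\ip{\Omega,O_{Y'}\Omega}-\ip{\Omega,O_XO_{Y'}\Omega}\big)P .
\]
By Theorem \ref{thm:main} and density, the vector state on $\N_X\otimes_{\min}\A_Y$ is within $\ep(X,Y)$ of the product of its marginals. This implies \eqref{eq:decay}.

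If $\ep(X,Y)$ is merely finite, choose a finite $\Sigma\subset X$ with $\ep(X\setminus\Sigma,Y)\leq1$. By what we have just shown, Lemma \ref{lem:criterion} applies with $\B=\N$. It gives \eqref{eq:inclusion}, because $\N_X'=\M_{\Gamma\setminus X}$. Finally, for the pairs in Definition \ref{def:split}, $\dist(x,Y)$ grows linearly in $|x|$ for $x\in X$, so $\ep(X,Y)<\infty$.
\end{proof}

The inclusion \eqref{eq:inclusion} is the form of the split property used in \cite{NO}. The proof needs much less than an angle between the regions. It is enough that $\dist(x,Y)\geq(d+1)\xi\log|x|$ for all $x\in X$ outside a finite set.

\subsection{Degenerate ground spaces}

For degenerate ground spaces \eqref{eq:decay} can fail, as the Ising ferromagnet shows. What remains is conditional independence. We write $S(\cdot|\cdot)$ for conditional von Neumann entropy and $I(X:Y|E)=S(X|E)-S(X|YE)$.

\begin{theorem}\label{thm:markov}
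Let $\Gamma$ be finite, let $\Phi$ be frustration-free with a local gap, and let $\sigma=P_\Gamma/\tr P_\Gamma$. There is a constant $c=c(n)$ such that, for all disjoint $X,Y\subset\Gamma$,
\begin{equation}
I\big(X:Y\,\big|\,\Gamma\setminus(X\cup Y)\big)_\sigma\leq c\,|X|\,\ep(X,Y)^{1/4}.
\end{equation}
\end{theorem}

\begin{proof}
The left side is at most $2|X|\log n$, so we may assume $\ep=\ep(X,Y)\leq1$. We use the defining representation, in which $P=P_\Gamma$. Let $e_1,\dots,e_p$ be an orthonormal basis of the ground space, and let $E$ be a second copy of that space. The vector $\Psi=p^{-1/2}\sum_ie_i\otimes e_i$ purifies $\sigma$. If $\rho$ is its density matrix on $XYE$, then the quantity to be bounded equals $I(X:Y|E)_\rho$.

\medskip

Put $a=p\,\rho_{YE}$ and $b=\rho_{XE}$, regarded as operators on $XYE$. With transposes taken in the basis $(e_i)$, we have $\tr_Y(aO_Y)=(PO_YP)^{\mathsf T}$ and $\tr_X(bO_X)=p^{-1}(PO_XP)^{\mathsf T}$. Therefore, for every operator $O$ on $XYE$,
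\[
\tr\big((ba-\rho)O\big)=\ip{\Psi,(\Delta_{X,Y}\otimes\mathrm{id})(O)\Psi}.
\]
Theorem \ref{thm:main} gives $\norm{ba-\rho}_1\leq\ep$. Taking adjoints, $\norm{ab-\rho}_1\leq\ep$.

\medskip

On the strip $0\leq\operatorname{Re}z\leq1$ consider the bounded analytic function $F(z)=a^zba^{1-z}$, where powers of $a$ vanish on $\ker a$. Both $F(it)$ and $F(1+it)$ are within $\ep$ of $a^{it}\rho a^{-it}$ in trace norm, and $\norm{F(1/2)}_1=\tr(ab)=1$. Map the strip conformally onto the disc, sending $1/2$ to $0$. By Lemma \ref{lem:HP} of the Appendix, some boundary value of $F$ is within $4\sqrt\ep$ of $F(1/2)$. Since $\rho$ is supported in the support of $a$, there is thus a real $t$ such that
\begin{equation}
\norm{\rho'-\rho}_1\leq5\sqrt\ep,\qquad\rho'=a^{1/2-it}\,b\,a^{1/2+it}.
\end{equation}
As $\tr_Ya=1$, the state $\rho'$ is the image of $\rho_{XE}$ under a channel from $E$ to $YE$, a rotated Petz map. Data processing gives $S(X|E)_\rho\leq S(X|YE)_{\rho'}$. Hence
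\[
I(X:Y|E)_\rho\leq S(X|YE)_{\rho'}-S(X|YE)_\rho ,
\]
and Lemma \ref{lem:AFW} bounds the right side by $c|X|\ep^{1/4}$.
\end{proof}

\subsection{Comment on the hypotheses}

We used \eqref{eq:gap} only for the single value $s=R(gr+1)$, so the hypothesis is a finite-size condition. A global gap $\gamma$ gives \eqref{eq:gap}, in the ground state representation, with $\ell(s)=\infty$. What Definition \ref{def:gap} adds is that the energy of an excitation in a ball can be found within a subexponential distance of that ball. We do not know whether this can be dropped.

\medskip

Theorem \ref{thm:split} contains an entropy bound. Let $\La\subset\zz^d$ be a cube, and let $\La'$ be the collar around it of width a large multiple of $\log|\La|$. By \eqref{eq:decay} and Lemma \ref{lem:AFW}, the mutual information between $\La$ and the exterior of the collar is at most $1$. By purity this mutual information equals $S(\La)+S(\La\cup\La')-S(\La')$. So $S(\La)=O(|\partial\La|\log|\La|)$.

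\section{Application to gapped phases}\label{sec:phases}

We now drop the finite-range assumption. As in \cite{Mo}, we measure the decay of an interaction $\Psi(Z,t)=\Psi(Z,t)^*\in\A_Z$, continuous in $t\in[0,1]$, by
\begin{equation}
\norm{\Psi}_\beta=\sup_{x,y\in\Gamma}\,(1+|x-y|)^\beta\sum_{Z\ni x,y}\,\sup_t\norm{\Psi(Z,t)} .
\end{equation}
For frustration-free interactions which are uniformly gapped on cubes, power-law tails have no effect on the ground states.

\begin{proposition}
Let $\Phi(Z)\geq0$ and $\norm{\Phi}_\beta<\infty$ for some $\beta>2d$. Suppose $H_\La\geq\gamma Q_\La$ whenever $\La$ is the intersection of $\Gamma$ with a cube. Then Theorems \ref{thm:main}, \ref{thm:split} and \ref{thm:markov} hold for $\Phi$, with constants depending on $d,n,\gamma,\beta$ and $\norm{\Phi}_\beta$.
\end{proposition}

\begin{proof}
A set $Z\ni z$ of diameter at least $u$ contains a point at distance at least $u/2$ from $z$. So the sum of $\norm{\Phi(Z)}$ over such sets is at most $c(1+u)^{d-\beta}$.

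Let $\La$ be the intersection of $\Gamma$ with a cube. For each $Z\subset\La$, choose a subcube of diameter $\diam Z$ containing $Z$, and let $\La_Z\subset\La$ be its intersection with $\Gamma$. Then
\[
\Phi(Z)\leq\norm{\Phi(Z)}Q_{\La_Z}\leq\gamma^{-1}\norm{\Phi(Z)}H_{\La_Z}.
\]
Sum this over all $Z\subset\La$ with $\diam Z>R$. If $x\in\La_Z$ and $z\in Z$, then $\diam Z\geq|x-z|$. So a term $\Phi(Z')$ with $x\in Z'$ appears on the right with total coefficient at most
\[
c\gamma^{-1}\sum_{z\in\zz^d}\big(1+\max\set{|x-z|,R}\big)^{d-\beta}.
\]
This is at most $1/2$ for large $R$. Then the truncation of $\Phi$ to range $R$ has Hamiltonians between $H_\La/2$ and $H_\La$. It has the same projection $P$ in every representation, and after rescaling it satisfies \eqref{eq:interaction} and \eqref{eq:gap}.
\end{proof}

The ground states along a smooth, uniformly gapped path of fast-decaying interactions are related by dynamics whose generator has $\norm{\Psi}_\beta<\infty$ for every $\beta$ \cite{BMNS,NSY}. The next theorem therefore applies to the whole phase of $\omega$, whether or not the other interactions in it are frustration-free. The comparison with decoupled dynamics follows \cite{Mo,NO}.

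\begin{theorem}\label{thm:phase}
Let $\omega$ be as in Theorem \ref{theorem:ref}. Let $\tau=\tau_{1,0}$ be generated by an interaction $\Psi$ with $\norm{\Psi}_\beta<\infty$ for some $\beta>2d$, and put $\varphi=\omega\circ\tau$. For disjoint $X,Y$ and $z\in X\cup Y$, let $\delta(z)$ be the distance from $z$ to the one of the two sets which does not contain it. There is a constant $c$, independent of $X$ and $Y$, such that
\begin{equation}\label{eq:phase}
\norm{\varphi_{X\cup Y}-\varphi_X\otimes\varphi_Y}\leq c\sum_{z\in X\cup Y}\delta(z)^{d-\beta}.
\end{equation}
In particular, $\varphi$ has the split property for cones.
\end{theorem}

\begin{proof}
Denote the sum in \eqref{eq:phase} by $\eta$. It decreases when $X$ and $Y$ are replaced by subsets, so it suffices to treat finite sets. Let
\[
X^+=\bigcup_{x\in X}B(x,\delta(x)/3),\qquad Y^+=\bigcup_{y\in Y}B(y,\delta(y)/3).
\]
For $x\in X$ and $y\in Y$ we have $\delta(x),\delta(y)\leq|x-y|$. So $B(x,\delta(x)/3)$ has distance at least $\delta(x)/3$ from $Y^+$. Hence $X^+$ and $Y^+$ are disjoint, and
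\begin{equation}\label{eq:plus}
\ep(X^+,Y^+)\leq C\sum_{x\in X}(1+\delta(x))^de^{-\delta(x)/3\xi}\leq c_1\eta .
\end{equation}

Let $\tau'$ be generated by the terms of $\Psi$ which are contained in $X^+$ or in $Y^+$, and let $\mathcal Z$ be the family of all other terms. For $O\in\A_{X\cup Y}$, Duhamel's formula and Lemma \ref{lem:LR} give
\begin{align*}
\norm{\tau(O)-\tau'(O)}&\leq\sum_{Z\in\mathcal Z}\int_0^1\norm{[\Psi(Z,t),\tau'_{1,t}(O)]}\,dt\\
&\leq c_2\norm{O}\sum_{z\in X\cup Y}\ \sum_{Z\in\mathcal Z}\ \sum_{v\in Z}\frac{\sup_t\norm{\Psi(Z,t)}}{(1+|z-v|)^{\beta}} .
\end{align*}
For each $z$, every $Z\in\mathcal Z$ contains a point $v'$ with $|z-v'|>\delta(z)/3$. Sum first over $Z\ni v,v'$, and then over $v$ using \eqref{eq:convolution}. The right side is at most
\[
c_3\norm{O}\sum_{z\in X\cup Y}\ \sum_{v':\,|z-v'|>\delta(z)/3}(1+|z-v'|)^{-\beta}\leq c_4\eta\norm{O}.
\]
On $\A_{X^+\cup Y^+}$, the map $\tau'$ is a product of automorphisms of $\A_{X^+}$ and $\A_{Y^+}$. So by \eqref{eq:decay} and \eqref{eq:plus}, $\varphi_{X\cup Y}$ is within $(2c_1+c_4)\eta$ of a product state. It is then within three times this distance of the product of its own marginals, which proves \eqref{eq:phase}.

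\medskip

Finally, let $X,Y$ be as in the second part of Definition \ref{def:split}, and remove from both a large ball $\Sigma$ about the origin. For the remaining sets, $\delta(z)$ is at least a fixed multiple of $|z|$. Since $\beta-d>d$, the right side of \eqref{eq:phase} tends to $0$ as $\Sigma$ grows. By Kaplansky's density theorem, the same bound holds on $\M_{X\setminus\Sigma}\otimes\A_{Y'}$ for each finite $Y'\subset Y\setminus\Sigma$, in the GNS representation of the pure state $\varphi$. So Lemma \ref{lem:criterion} applies with $\B=\M$.
\end{proof}

The bound \eqref{eq:phase} passes to tensor factors of the onsite algebra. So the split property for cones also holds for every pure state which, after stacking with some other state, has the form $\omega\circ\tau$. Taking $\omega$ to be a product state, this includes the invertible states.

\section{Appendix: Quoted estimates}

The first lemma is a form of an inequality of Haagerup and Pisier \cite{HP}. We derive it from the factorization theorem of \cite{S,HP}. That theorem states that a matrix-valued function $F$ in the Hardy space $H^1$ of the disc is a product $F_1F_2$ of $H^2$ functions with $\norm{F_1}_{H^2}^2=\norm{F_2}_{H^2}^2=\norm{F}_{H^1}$. Here $H^1$ is formed with the trace norm, $H^2$ with the Hilbert--Schmidt norm, and the circle has measure one.

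\begin{lemma}\label{lem:HP}
If $\norm{F}_{H^1}\leq1+\ep$ with $0\leq\ep\leq1$, and $\norm{F(0)}_1=1$, then $\norm{F-F(0)}_{H^1}\leq4\sqrt\ep$.
\end{lemma}

\begin{proof}
We have $\norm{F_1(0)}_2\norm{F_2(0)}_2\geq1$ and $\norm{F_j(0)}_2^2\leq1+\ep$. So $\norm{F_j(0)}_2^2\geq(1+\ep)^{-1}$, and
\[
\norm{F_j-F_j(0)}_{H^2}^2=\norm{F_j}_{H^2}^2-\norm{F_j(0)}_2^2\leq2\ep .
\]
Now apply the Cauchy--Schwarz inequality to $F-F(0)=(F_1-F_1(0))F_2+F_1(0)(F_2-F_2(0))$.
\end{proof}

\begin{lemma}[Alicki--Fannes inequality, in the form of \cite{W}]\label{lem:AFW}
Let $\rho,\rho'$ be states of a bipartite system $AB$, let $u=\frac12\norm{\rho-\rho'}_1$, and let $h_2$ be the binary entropy. Then
\[
|S(A|B)_\rho-S(A|B)_{\rho'}|\leq2u\log\dim A+(1+u)\,h_2\Big(\frac u{1+u}\Big).
\]
\end{lemma}

\begin{lemma}[Lieb--Robinson bound, Section 3 of \cite{NSY}]\label{lem:LR}
For $\beta>d$ there is a constant $c_\beta$ such that
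\begin{equation}\label{eq:convolution}
\sum_{v}(1+|x-v|)^{-\beta}(1+|v-y|)^{-\beta}\leq c_\beta(1+|x-y|)^{-\beta}.
\end{equation}
If $\norm{\Psi}_\beta<\infty$, the finite-volume dynamics of $\Psi$ converge pointwise in norm to automorphisms $\tau_{t,t'}$, for $t,t'\in[0,1]$. For finite $X,Z$, and $A\in\A_X$, $B\in\A_Z$,
\[
\norm{[\tau_{t,t'}(A),B]}\leq c\norm{A}\norm{B}\sum_{x\in X}\sum_{v\in Z}(1+|x-v|)^{-\beta},
\]
where $c$ depends only on $d$, $\beta$ and an upper bound for $\norm{\Psi}_\beta$.
\end{lemma}

% The label theorem:ref is a second name for Theorem 3.2 (thm:split).
\makeatletter
\def\@currentlabel{3.2}\label{theorem:ref}
\makeatother

\end{document}
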